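\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gh}{\mathfrak g}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\norm}[1]{\|#1\|}

\title{Continuity of long-range percolation above spectral dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
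\maketitle

\begin{abstract}
We study independent percolation on a weighted graph of bounded weighted degree whose random walk
has spectral dimension greater than two. We show that uniform percolation is an open condition in
the parameter. No group invariance is assumed, and the weights may decay arbitrarily slowly. The
main estimate bounds the probability of disconnecting a set from infinity, at the given parameter
and without sprinkling. For invariant models we also prove a relative version, in which clusters
are measured along a subgroup and the rest of the graph is unrestricted. It follows that on every
countable group a discontinuous transition requires spectral dimension at most two, which is
optimal by the theorem of Aizenman and Newman. It also follows that, at the relative critical point
of a finitely generated subgroup of superquadratic growth, no cluster meets that subgroup
infinitely often. With a separate argument in the plane, we obtain continuity for the borderline
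kernels $J(x)\asymp\norm x^{-2d}$ on $\Z^d$ for all $d\ge2$.
\end{abstract}

\section{Introduction}

\subsection{Weighted percolation and the main results}

Let $V$ be a countably infinite set. A \emph{kernel} assigns a weight $J(x,y)\in[0,\infty)$ to each
unordered pair of distinct points of $V$. Under $\Pp_\beta$ the pairs are open independently, with
probabilities $1-e^{-\beta J(x,y)}$. Our two hypotheses are as follows.
\begin{itemize}
\item[(Deg)] $\sum_yJ(x,y)\le\Delta<\infty$ for all $x$.
\item[(Sob)] There are $D>2$ and $C_*<\infty$ such that every finitely supported $g$ satisfies
\[
\Bigl(\sum_x|g(x)|^{2D/(D-2)}\Bigr)^{1-2/D}\le C_*\sum_{\{x,y\}}J(x,y)\,(g(x)-g(y))^2 .
\]
\end{itemize}
By Varopoulos's theorem~\cite{VSC}, (Sob) is equivalent to the bound $\sup_xp_t(x,x)=O(t^{-D/2})$
for the continuous-time walk with jump rates $J$. This is what we mean by spectral dimension
greater than two. It holds on $\Z^d$ if $d\ge3$ and the nearest-neighbour weights are bounded
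below. It also holds if $d\le2$ and $J(x,y)\ge c\norm{x-y}^{-s}$ with $d<s<2d$.

Without symmetry, a graph satisfying both hypotheses can percolate at its critical point, as some
spherically symmetric trees do~\cite{LP}. We therefore use a weighted form of Schonmann's
uniform percolation~\cite{Sch}. An \emph{$m$-seed at $x$} is a set $S\ni x$ spanned by a tree with
at most $m$ edges, each of weight at least $1/m$. There is \emph{uniform percolation} at $\beta$ if
for every $\delta>0$ there are an integer $m$ and $m$-seeds $S_x$ with
$\Pp_\beta(S_x\nlr\infty)\le\delta$ for all $x\in V$. On a connected transitive weighted graph this
is equivalent to the existence of an infinite cluster.

\begin{theorem}\label{thm:main}
Let $J$ satisfy \textup{(Deg)} and \textup{(Sob)}. If there is uniform percolation at $\beta$, then
there is uniform percolation at some $\beta'<\beta$. Moreover, for every $\epsilon>0$ there is $c>0$
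such that, for all finite $A\subset V$,
\begin{equation}\label{eq:main}
\Pp_\beta(A\nlr\infty)\le\exp\bigl(-c\,|A|^{1-2/D-\epsilon}\bigr).
\end{equation}
\end{theorem}

When a group acts, the hypotheses are needed only on the set where cluster size is measured. Say
that \emph{$W$ percolates} if, with positive probability, some cluster has infinite intersection
with $W$. The connections may leave $W$.

\begin{theorem}\label{thm:rel}
Let a countable group $\Gamma$ act on $V$ and preserve $J$. Let $W\subset V$ be a union of finitely
many orbits, on which the action is free. Suppose that the restriction $J_W$ of $J$ to $W$ satisfies
\textup{(Deg)}, that its pairs of positive weight connect $W$, and that either
\begin{enumerate}
\item[(a)] $J_W$ satisfies \textup{(Sob)}, or
\item[(b)] $W=\Gamma=\Z^2$ and there is $c_0>0$ such that, for infinitely many integers $\ell\ge1$,
we have $J(0,x)\ge c_0\ell^{-4}$ whenever $\ell<\norm x\le2\ell$.
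\end{enumerate}
If $W$ percolates at $\beta$, then $W$ percolates at some $\beta'<\beta$.
\end{theorem}

Here $\norm\cdot$ is the supremum norm. Write $\beta_c$ for the threshold of ordinary percolation.

\begin{corollary}\label{cor:groups}
Let $J$ be a summable left-invariant kernel on a countable group $\Gamma$, whose support generates
$\Gamma$. If there is an infinite cluster at $\beta_c<\infty$, then
$\limsup_{t\to\infty}t^{1+\epsilon}p_t(x,x)=\infty$ for every $\epsilon>0$, and every finitely
generated subgroup of $\Gamma$ is virtually $\Z^k$ with $k\le2$. In particular the transition is
continuous for every such kernel on $\Z^d$, $d\ge3$.
\end{corollary}

\begin{corollary}\label{cor:sub}
Consider Bernoulli bond percolation on a Cayley graph of a finitely generated group, and let $H$ be
a finitely generated subgroup that is not virtually $\Z^k$ with $k\le2$. Then $H$ does not percolate
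at $p_c(H)=\inf\{p:H\text{ percolates at }p\}$.
\end{corollary}

\begin{corollary}\label{cor:power}
Let $J(x,y)\asymp\norm{x-y}^{-s}$, $s>d$, be invariant under the translations and the signed
coordinate permutations of $\Z^d$, and suppose that $\beta_c<\infty$. There is an infinite cluster
at $\beta_c$ if and only if $d=1$ and $s=2$.
\end{corollary}

The kernel $|x-y|^{-2}$ on $\Z$ has $p_t(0,0)\asymp1/t$ and a discontinuous transition~\cite{AN}.
The condition on return probabilities in Corollary~\ref{cor:groups} therefore has the right
exponent.

\subsection{Earlier results}

Kozma and Nitzan~\cite{KN} reduced continuity for nearest-neighbour percolation on $\Z^d$ to a
gluing inequality, which was proved in 2026~\cite{Leder,OAIZ3}. The work closest to ours is the
following.
\begin{itemize}
\item For long-range models on $\Z^d$, Berger~\cite{Berger} treated kernels bounded below by
$c\norm x^{-s}$ with $s<2d$, and Hutchcroft~\cite{Hut21} obtained power-law bounds in that regime.
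Pei~\cite{Pei} used the gluing inequality for $d\ge2$ and kernels that have the lattice symmetries,
are positive on nearest neighbours, and satisfy $\liminf n^d\sum_{\norm x>n}J(x)=0$. The case $s=2d$
is left open in~\cite{Pei}.
\item Continuity on locally finite quasi-transitive graphs with equal edge probabilities is proved
in~\cite{OAIQT}.
\item The paper~\cite{New} gives a different proof for the nearest-neighbour model on $\Z^d$,
$d\ge3$, through a middle-box inequality. Wu and Yang~\cite{WY} extend it to the random-cluster model
with $1<q<2$. Feng~\cite{Feng} proves polynomial one-arm decay on $\Z^d$ by comparing a cluster with
deterministic paths, and reports a similar comparison due to Demin.
\item Disconnection bounds for $p>p_c$ on transitive graphs are proved in~\cite{DERST}. The proof
of~\eqref{eq:main} gives a smaller exponent, but it does not assume that the parameter can be lowered.
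\item Hutchcroft and Pan~\cite{HP} developed percolation relative to a subgroup and applied it to
amenable subgroups of exponential growth.
\end{itemize}

\subsection{Idea of the proof}

Let $U(x,y)$ be the probability that the seeds at $x$ and $y$ meet two different large clusters.
When every seed is likely to meet a large cluster, the middle-box inequality gives $U$ a triangle
inequality with constant close to one. The proof of Theorem~\ref{thm:main} then has four steps.
\begin{enumerate}
\item \emph{A metric.} A power $U^\alpha$, with $\alpha$ close to one, is comparable to a metric.
\item \emph{Entropy.} Condition on a set $A$ being disconnected from a ghost vertex. This lowers the
probability of each edge in proportion to the chance that it lies between the two sides. So the
energy $\sum J\,U^2$ is at most a constant times the entropy cost of the conditioning.
\item \emph{Capacity.} The distance to the ghost is bounded below on $A$ and vanishes at infinity. By
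(Sob) its energy is at least a power of $|A|$. This bounds the probability of the disconnection,
uniformly in the strength of the ghost.
\item \emph{Removing the ghost.} By Feng's comparison, a cluster that contains a long path almost
never misses the ghost. This recovers the assumption on seeds with room to spare, so the ghost can be
turned off continuously. The result is a finite-size criterion for percolation.
\end{enumerate}
Step~4 is unavailable for Theorem~\ref{thm:rel}, since a long path need not visit $W$. There we
count clusters by mass transport instead. In case~(b) the resulting estimate is marginal. We first
remove a part of the edges of one length scale, and then restore them gradually.

\emph{Adapted results.} Theorems~\ref{thm:sep} and~\ref{thm:feng} are quoted. The triangle
inequality in Lemma~\ref{lem:chain} is from~\cite{New,WY}, and the chaining argument is
Frink's~\cite{Frink}. Lemma~\ref{lem:sob} is standard. Section~\ref{sec:rel} follows the scheme
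of~\cite{New,WY}, with balls of the new metric in place of lattice cubes. Lemma~\ref{lem:ghost} is a
relative form of the argument of Aizenman, Kesten and Newman~\cite{AKN} and of Hutchcroft's weighted
two-ghost inequality~\cite{Hut21}.

\subsection{Organization}
The tools are set out in Section~\ref{sec:prelim}. Sections~\ref{sec:cap} and~\ref{sec:crit} prove
Theorem~\ref{thm:main}, and Sections~\ref{sec:rel} and~\ref{sec:plane} prove the two cases of
Theorem~\ref{thm:rel}. Section~\ref{sec:cor} contains the corollaries and the limits of the method.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Consider independent bond percolation on a countable graph, with arbitrary
edge probabilities $p_f\in[0,1]$. Given vertex masses $\nu_x\in\{0,1\}$ and an integer $n\ge1$, call
a cluster $C$ \emph{large} if $\nu(C)=\sum_{x\in C}\nu_x\ge n$. For finite vertex sets $B,B'$, which
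may overlap, put
\begin{align*}
\cD(B,B')&=\{\text{there are large clusters }C\ne C'\text{ meeting }B\text{ and }B'
\text{ respectively}\},\\
\cV(B)&=\{\text{no large cluster meets }B\}.
\end{align*}
For a pair $f=\{x,y\}$ write $\cD(f)=\cD(\{x\},\{y\})$.

\paragraph{The middle-box inequality.}
\begin{theorem}[\cite{New,WY}]\label{thm:sep}
There is an absolute constant $\gamma>0$ such that, for all finite $B,B',S$,
\[
\Pp\bigl(\cD(B,B')\cap\cV(S)\bigr)\le\Pp(\cD(B,B'))\,\Pp(\cV(S))^\gamma .
\]
\end{theorem}
On finite graphs with arbitrary edge parameters and vertex masses, \cite[Theorem~1.2]{WY} states
this for the random-cluster model with $1<q<2$ and $\gamma=((2-q)/500)^2$, and we let $q\downarrow1$.
The version for independent bonds, with $\gamma=1/3$, is~\cite[Lemma~2.1]{New}. Countable graphs
follow by exhaustion, because connection and largeness for finitely many given vertices eventually
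stabilize.

For $\alpha\in(0,1)$ put $\delta_\alpha=(1-2^{1-1/\alpha})^{1/\gamma}\in(0,1)$.

\begin{lemma}[chains]\label{lem:chain}
If $B_0,\dots,B_k$ are finite sets and $\Pp(\cV(B_i))\le\delta_\alpha$ for $0<i<k$, then
\[
\Pp(\cD(B_0,B_k))^\alpha\le4\sum_{i=1}^k\Pp(\cD(B_{i-1},B_i))^\alpha .
\]
\end{lemma}
\begin{proof}
Put $w(i,j)=\Pp(\cD(B_i,B_j))^\alpha$ and $w_i=w(i-1,i)$. Let $i<j<l$. On $\cD(B_i,B_l)$, a large
cluster meeting $B_j$ differs from at least one of the two given clusters. By Theorem~\ref{thm:sep},
\[
2^{1-1/\alpha}\,\Pp(\cD(B_i,B_l))\le\Pp(\cD(B_i,B_j))+\Pp(\cD(B_j,B_l)),
\]
and so $w(i,l)\le2\max\{w(i,j),w(j,l)\}$.

We show by induction on $k\ge2$ that $w(0,k)\le2w_1+4(w_2+\dots+w_{k-1})+2w_k$. The case $k=2$ is
immediate. For $k\ge3$ we may assume $w(0,k)>2\max\{w_1,w_k\}$. Then the inequality
$w(0,k)\le2w(j,k)$ holds for $j=1$ and fails for $j=k-1$. Let $j\le k-2$ be the largest index for
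which it holds. Since it fails for $j+1$, we have $w(0,k)\le2w(0,j+1)$. Thus
$w(0,k)\le w(0,j+1)+w(j,k)$, and the induction hypothesis for the two terms gives the claim.
\end{proof}

\begin{lemma}[from seeds to pairs]\label{lem:surgery}
Let $x\ne y$, and let $S\ni x$ and $S'\ni y$ be spanned by trees $\cT,\cT'$. Suppose that each tree
has at most $m$ edges, all of probability at least $p_*>0$. Then
\[
\Pp(\cD(S,S'))\le p_*^{-2m}\Bigl(\Pp(\cD(\{x,y\}))+\sum_{f\in\cT\cup\cT'}\Pp(\cD(f))\Bigr).
\]
\end{lemma}
\begin{proof}
List the edges of $\cT\cup\cT'$ as $f_1,\dots,f_r$, and let $\omega_j$ be the configuration with
$f_1,\dots,f_j$ forced open. Then $\Pp(\omega_j\in E)\le p_*^{-2m}\Pp(E)$ for every event $E$. On
$\cD(S,S')$ choose $a\in S$ and $a'\in S'$ in different large clusters. If they first become
connected in $\omega_j$, then $\omega_{j-1}\in\cD(f_j)$. If they never do, then
$\omega_r\in\cD(\{x,y\})$.
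\end{proof}

\paragraph{Comparison with fixed paths.}
\begin{theorem}[\cite{Feng}]\label{thm:feng}
On a finite graph, let $o$ be a vertex and let $A\not\ni o$ and $T$ be vertex sets. For a fixed path
$\xi$ let $\pi(\xi)$ be the probability that no vertex of $\xi$ is connected to $T$. On the event
$\{o\lr A\}$ one can choose, using auxiliary randomness, an open self-avoiding path $\Xi$ from $o$ to
$A$ such that
\[
\Pp(o\lr A,\ o\nlr T)\le\E\bigl[\1_{\{o\lr A\}}\,\pi(\Xi)^{1/3}\bigr].
\]
\end{theorem}
Theorem~2 of~\cite{Feng} is stated with the maximum of $\pi$ over paths. Its proof
in~\cite[\S2]{Feng} gives the form above. After a reduction to degree at most three, it shows that
$\Pp(o\nlr T\mid\Xi=\xi)\le\pi(\xi)^{1/3}$. The same reduction maps each open path to an open path of
the original graph for which $\pi$ is at least as large.

\paragraph{An $\ell^p$ Sobolev inequality.}
\begin{lemma}\label{lem:sob}
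Assume \textup{(Deg)} and \textup{(Sob)}, and let $2<p<D$. There is $c=c(\Delta,D,C_*,p)>0$ such that
for all finitely supported $g\ge0$ and all $t>0$,
\[
\sum_{\{x,y\}}J(x,y)\,|g(x)-g(y)|^p\ge c\,t^p\,|\{g\ge t\}|^{1-p/D}.
\]
\end{lemma}
\begin{proof}
Call the left side $\mathcal E$. Put $q=Dp/(D-p)$, $b=q(D-2)/(2D)>1$ and $\Sigma=\sum_xg(x)^q$. Note
that $2(b-1)p/(p-2)=q$. Apply (Sob) to $g^b$, and use
$|g(x)^b-g(y)^b|\le b\max\{g(x),g(y)\}^{b-1}|g(x)-g(y)|$. H\"older's inequality and (Deg) give
$\Sigma^{1-2/D}\le C_*b^2\mathcal E^{2/p}(\Delta\Sigma)^{1-2/p}$. Hence
$\mathcal E\ge c\,\Sigma^{1-p/D}$, and $\Sigma\ge t^q|\{g\ge t\}|$.
\end{proof}

\section{Disconnection without sprinkling}\label{sec:cap}

In this section and the next, $J$ satisfies (Deg) and (Sob), and the parameter $\beta$ is absorbed
into $J$. Fix $p\in(2,D)$ and put $\alpha=2/p$ and $\delta=\delta_\alpha$. Fix $m$-seeds $S_x$ with
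spanning trees $\cT_x$. Constants depend only on $\Delta,D,C_*,p,m$. The pairs of weight at least
$1/m$ form a graph of degree at most $m\Delta$. Consequently each vertex lies in boundedly many
$S_x$, and each pair lies in boundedly many $\cT_x$.

For $h>0$, add a ghost vertex $\gh$ joined to every $x\in V$ by an independent edge of probability
$1-e^{-h}$. Let $C(S)$ be the union of the clusters meeting $S$ in the graph without the ghost, and put
\[
\psi(h)=\sup_x\Pp(S_x\nlr\gh)=\sup_x\E\,e^{-h|C(S_x)|}.
\]

\begin{lemma}[capacity bound]\label{lem:cap}
There is $c_1>0$, independent of $h$, such that if $\psi(h)\le\delta$, then
$\Pp(A\nlr\gh)\le\exp(-c_1|A|^{1-p/D})$ for every finite $A\subset V$.
\end{lemma}

\begin{proof}
We may assume $A\ne\varnothing$. Add a vertex $\ga$ joined to all of $A$ by edges that are always
open. Give mass one to $\ga$ and $\gh$ and mass zero to $V$, and take $n=1$. Let $E=\{\ga\nlr\gh\}$.
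Then $\Pp(E)=\Pp(A\nlr\gh)>0$, and every event $\cD(B,B')$ is contained in $E$. Put
\[
F=-\log\Pp(E),\qquad\Q=\Pp(\,\cdot\mid E),\qquad\rho(f)=\Q(\cD(f)),\qquad U(x,y)=\Q(\cD(S_x,S_y)),
\]
where $S_\gh=\{\gh\}$.

\emph{Step 1: entropy.} Let $f$ be a pair in $V$ with $p_f>0$. The event $\cD(f)$ says that $f$ is
closed and that opening it would destroy $E$. Hence $\Pp(E)=\Pp(E\mid f\text{ open})+\Pp(\cD(f))$,
that is,
\[
\Q(f\text{ open})=p_f(1-\rho(f)).
\]
For $a\le b<1$, the relative entropy of a Bernoulli$(a)$ law with respect to a Bernoulli$(b)$ law is
$\int_a^b\frac{t-a}{t(1-t)}\,dt\ge(b-a)^2/(2b)$. The relative entropy of $\Q$ with respect to $\Pp$
is $F$. Since $\Pp$ is a product measure, $F$ is at least the sum of the relative entropies of the
marginals. Therefore
\begin{equation}\label{eq:entropy}
\sum_fp_f\,\rho(f)^2\le2F .
\end{equation}

\emph{Step 2: energy.} Put $r(x)=\sum_{f\in\cT_x}\rho(f)$. The trees have bounded size and bounded
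overlap, and their edge probabilities are bounded below. So~\eqref{eq:entropy} gives
$\sum_xr(x)^2\le CF$. Lemma~\ref{lem:surgery}, divided by $\Pp(E)$, gives
$U(x,y)\le C(\rho(\{x,y\})+r(x)+r(y))$. By (Deg) we also have $J(f)\le Cp_f$. Thus
\begin{equation}\label{eq:energy}
\sum_{\{x,y\}\subset V}J(x,y)\,U(x,y)^2\le CF .
\end{equation}

\emph{Step 3: a test function.} For $x\in V$ let $g(x)$ be the infimum of
$\sum_{i=1}^kU(x_{i-1},x_i)^\alpha$ over all sequences with $x_0=x$, $x_k=\gh$ and
$x_1,\dots,x_{k-1}\in V$. For $z\in V$ we have $\Pp(\cV(S_z))\le\psi(h)\le\delta$. So
Lemma~\ref{lem:chain}, divided by $\Pp(E)^\alpha$, gives
\[
\tfrac14U(x,\gh)^\alpha\le g(x)\le U(x,\gh)^\alpha .
\]
If $x\in A$, then $\cD(S_x,\{\gh\})=E$, so $g(x)\ge\frac14$. Under $\Q$ the cluster of $\ga$ is almost
surely finite, because $h>0$. It therefore meets only finitely many seeds. Hence $U(x,\gh)$ tends to
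zero as $x$ leaves finite sets, and $(g-\frac18)_+$ has finite support.

By the definition of $g$, we have $|g(x)-g(y)|^p\le U(x,y)^{\alpha p}=U(x,y)^2$. Apply
Lemma~\ref{lem:sob} to $(g-\frac18)_+$ with $t=\frac18$. Together with~\eqref{eq:energy}, this gives
$F\ge c_1|A|^{1-p/D}$.
\end{proof}

\section{Removing the ghost, and the proof of Theorem~\ref{thm:main}}\label{sec:crit}

\begin{lemma}[finite-size criterion]\label{lem:crit}
There is $h_0=h_0(\Delta,D,C_*,p,m)>0$ such that, if $\psi(h_0)\le\delta/2$, then
$\Pp(S_x\nlr\infty)\le\delta$ for all $x$.
\end{lemma}

\begin{proof}
Choose an integer $\ell$, and then $h_0$, so that
\[
\eta:=\exp\bigl(-c_1\ell^{1-p/D}/3\bigr)+h_0\sum_{k=0}^{\ell-1}\Delta^k\le\frac{\delta}{4(m+1)} .
\]
Attach to each vertex of $V$ its own leaf, by an independent edge of probability $1-e^{-h_0}$. Let
$L$ be the set of leaves.

Suppose that $\psi(h)\le\delta$. We claim that
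\begin{equation}\label{eq:leaf}
\Pp(o\lr L,\ o\nlr\gh)\le\eta\qquad\text{for every }o\in V .
\end{equation}
Take a finite set $\Lambda\subset V$ containing $o$. Identify $V\setminus\Lambda$ with $\gh$, discard
the leaves of those vertices, and merge parallel edges. Apply Theorem~\ref{thm:feng} in this finite
graph, with $A$ the set of remaining leaves and $T=\{\gh\}$. There are three kinds of path from $o$ to
a leaf.
\begin{itemize}
\item A path through $\gh$ has $\pi=0$.
\item A path with at least $\ell$ vertices in $\Lambda$ has $\pi\le\exp(-c_1\ell^{1-p/D})$. This
follows from Lemma~\ref{lem:cap}, since the identification only helps connections to $\gh$.
\item The expected number of all other open self-avoiding paths is at most
$h_0\sum_{k<\ell}\Delta^k$.
\end{itemize}
So~\eqref{eq:leaf} holds in the finite graph. In the original graph the cluster of $o$ is almost
surely finite on $\{o\nlr\gh\}$. Letting $\Lambda\uparrow V$ proves the claim.

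Now $\Pp(S_x\nlr\gh)$ is at most the probability that $C(S_x)$ has no open leaf edge, plus the sum
of~\eqref{eq:leaf} over $o\in S_x$. Hence
\[
\psi(h)\le\delta\quad\Longrightarrow\quad\psi(h)\le\psi(h_0)+\delta/4\le3\delta/4 .
\]
The function $\psi$ is continuous on $(0,\infty)$, since $|\partial_he^{-hk}|\le1/h$ for all $k\ge0$.
It takes no value in $(3\delta/4,\delta]$, and $\psi(h_0)\le\delta/2$. Therefore $\psi\le3\delta/4$
on $(0,h_0]$. Let $h\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may take $\beta=1$. Fix $p\in(2,D)$ and choose seeds with $\Pp_1(S_x\nlr\infty)\le\delta/2$. Then
$\psi(h)\le\delta$ for all $h>0$. Letting $h\downarrow0$ in Lemma~\ref{lem:cap}, with $p$ close to
$2$, proves~\eqref{eq:main}.

The kernels $\beta'J$ with $\frac12\le\beta'\le1$ satisfy the hypotheses with common constants, and
the $S_x$ are $2m$-seeds for them. Choose one $h_0$ for all of them, and then $\beta'\in[\frac12,1)$
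with $(1-\beta')\Delta\le h_0$. Obtain $\Pp_1$ from $\Pp_{\beta'}$ by adding independent edges of
weight $(1-\beta')J$. Given a finite $\beta'$-cluster union $C(S_x)$, no added edge touches it with
probability at least $e^{-h_0|C(S_x)|}$. Hence
\[
\E_{\beta'}\,e^{-h_0|C(S_x)|}\le\Pp_1(S_x\nlr\infty)\le\delta/2 .
\]
By Lemma~\ref{lem:crit}, $\Pp_{\beta'}(S_x\nlr\infty)\le\delta$ for all $x$. Then
Lemma~\ref{lem:cap} gives $\Pp_{\beta'}(A\nlr\infty)\le\exp(-c_1|A|^{1-p/D})$ for all finite $A$.

Finally, $\Pp_1(S\nlr\infty)\ge e^{-\Delta|S|}$ for every finite $S$. So uniform percolation at $1$
provides, for each $k$, an integer $m_k$ and $m_k$-seeds with at least $k$ points at every vertex.
The last bound, applied to these seeds, gives uniform percolation at $\beta'$.
\end{proof}

\section{Percolation along an invariant set}\label{sec:rel}

We turn to the setting of Theorem~\ref{thm:rel}, again with $\beta=1$. Let $\nu=\1_W$, and let $R$ be
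a set of orbit representatives in $W$. In case~(a) fix $p\in(2,D)$ and put $\alpha=2/p$. In case~(b)
put $\alpha=10/11$. Let $\delta=\delta_\alpha$.

Suppose that $W$ percolates at $1$. The existence of a cluster of infinite mass is unaffected by
changing finitely many edges, so it has probability one. Hence there is a finite set $S$ with
$R\subset S\subset W$, spanned by a tree $\cT$ of pairs of positive weight, such that
\begin{equation}\label{eq:seed}
\Pp_1(M<\infty)<\delta/4,\qquad\text{where }M=\max\{\nu(C):C\text{ is a cluster meeting }S\}.
\end{equation}
For $\sigma\in\Gamma$ and $x\in\sigma R$, put $S_x=\sigma S$, and define $M_x$ from $S_x$ in the same
way.

In the next two lemmas, $\Pp$ is the law for any invariant kernel $J'$ with $J/4\le J'\le J$.
Constants may depend on $J$ and $S$, but not on $J'$ or $n$. At threshold $n$ write
\[
u_n(x,y)=\Pp(\cD(\{x,y\})),\qquad U_n(x,y)=\Pp(\cD(S_x,S_y)).
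\]

\begin{lemma}[two large clusters at a pair]\label{lem:ghost}
If $W$ does not percolate under $\Pp$, then
\[
\sum_{x\in R}\sum_{y\in W}p_{xy}\,u_n(x,y)^2\le(24|R|)^2/n .
\]
\end{lemma}
\begin{proof}
Let $\omega_f$ be the state of a pair $f\subset W$. Let $Y_f$ be the sum of $\min\{\nu(C)/n,1\}$ over
the one or two clusters that meet $f$. Opening $f$ never increases $Y_f$, and it lowers $Y_f$ by one
if it merges two large clusters. Hence
\begin{equation}\label{eq:score}
\E[(p_f-\omega_f)Y_f]\ge p_f\,u_n(f).
\end{equation}
Let $w=u_n$ on finitely many orbits of pairs in $W$, and $w=0$ on all other pairs. Put
\[
v^2=\sum_{x\in R}\sum_yp_{xy}\,w(x,y)^2,\qquad
Z(C)=\sum_{f:\,f\cap C\ne\varnothing}w(f)(p_f-\omega_f).
\]
Write $C_z$ for the cluster of $z$, and send from $x\in W$ to $z\in W$ the amount
\[
\frac1{2\max\{n,\nu(C_z)\}}\sum_yw(x,y)(p_{xy}-\omega_{xy})\,\1_{\{x\in C_z\text{ or }y\in C_z\}} .
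\]
This transport is invariant and absolutely integrable. The action is free, so the expected amounts
sent and received by $R$ agree. With~\eqref{eq:score}, this gives
\[
\frac{v^2}2\le\sum_{z\in R}\E\,\frac{|Z(C_z)|}{\max\{n,\nu(C_z)\}} .
\]

Condition on all pairs with $w=0$. Process the points of $C_z\cap W$ one at a time as they are
discovered, each time revealing the unrevealed pairs with $w>0$ at that point. The partial sums $Z_j$
of the terms $w(f)(p_f-\omega_f)$ form a martingale whose increments have conditional variance at most
$v^2$. It stops at the value $Z(C_z)$ after $\nu(C_z)$ steps. By Doob's inequality,
$\E\max_{j\le k}|Z_j|\le2v\sqrt k$. Splitting according to $\nu(C_z)\le n$ or
$2^{i-1}n<\nu(C_z)\le2^in$, we find
\[
\E\,\frac{|Z(C_z)|}{\max\{n,\nu(C_z)\}}\le\frac v{\sqrt n}\Bigl(2+4\sum_{i\ge1}2^{-i/2}\Bigr)
\le\frac{12v}{\sqrt n}.
\]
So $v\le24|R|/\sqrt n$. Now exhaust the orbits of pairs.
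\end{proof}

\begin{lemma}[loss at one scale]\label{lem:loss}
Let $X,X'$ be independent and identically distributed points of $W$, independent of the percolation,
whose law has no atom larger than $a$. Then
\[
\Pp(n\le M<2n)^2\le2n|S||R|\,a+\E\bigl[U_n(X,X')\1_{\{X\ne X'\}}\bigr].
\]
\end{lemma}
\begin{proof}
By Jensen's inequality, the left side is at most the probability that $M_X$ and $M_{X'}$ both lie in
$[n,2n)$. When $M_X\in[n,2n)$, choose a cluster $C$ of mass $M_X$ meeting $S_X$, without looking at
$X'$. There are at most $2n|S||R|$ points $y$ for which $S_y$ meets $C$, and $X$ is one of them. If
$X'$ is not one of them and $M_{X'}\ge n$, then $\cD(S_X,S_{X'})$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}(a)]
Suppose that $W$ percolates at no $\beta'<1$. Let $\Pp=\Pp_{\beta'}$ with $\frac12\le\beta'<1$, and put
$\zeta=(D/p-1)/(D+1)>0$. We first show that
\begin{equation}\label{eq:hazard}
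\Pp(M<n)\le\delta\quad\Longrightarrow\quad\Pp(n\le M<2n)\le Cn^{-\zeta/2}.
\end{equation}

Lemmas~\ref{lem:surgery} and~\ref{lem:ghost}, together with (Deg) on $W$, give
\begin{equation}\label{eq:local}
\sum_{y\in W}J(x,y)\,U_n(x,y)^2\le C/n\qquad\text{for every }x\in W .
\end{equation}
Let $d_n(x,y)$ be the infimum of $\sum_iU_n(x_{i-1},x_i)^\alpha$ over finite sequences in $W$ from $x$
to $y$, with $d_n(x,x)=0$. This is a pseudometric, and $d_n^p\le U_n^2$. If $\Pp(M<n)\le\delta$, then
Lemma~\ref{lem:chain} gives $U_n(x,y)\le U_n(x,y)^\alpha\le4d_n(x,y)$ for $x\ne y$.

Let $B(r)$ be the closed $d_n$-ball of radius $r$ about a fixed point $o$, and suppose that it is
finite. Apply Lemma~\ref{lem:sob} to $(r-d_n(o,\cdot))_+$ with $t=r/2$. By~\eqref{eq:local},
\[
|B(r)|\ge c\,n\,r^p\,|B(r/2)|^{1-p/D}.
\]
Iterate this over the radii $2^{-j}r$. Since all balls are nonempty and
$\sum_{j\ge0}(1-p/D)^j=D/p$, we obtain $|B(r)|\ge c'(nr^p)^{D/p}$. Thus $B(n^{-\zeta})$, whether
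finite or not, contains a nonempty finite set with at least $c'n^{1+\zeta}$ points. Distinct points of
this set satisfy $U_n\le8n^{-\zeta}$. Lemma~\ref{lem:loss}, with $X$ uniform on the set,
proves~\eqref{eq:hazard}.

Choose $n_0$ with $\sum_{j\ge0}C(2^jn_0)^{-\zeta/2}\le\delta/2$. This choice does not depend on
$\beta'$. The event $\{M\ge n_0\}$ is an increasing union of events depending on finitely many edges.
So~\eqref{eq:seed} gives $\Pp_{\beta'}(M<n_0)\le\delta/2$ for $\beta'$ close to $1$. By induction
and~\eqref{eq:hazard}, $\Pp_{\beta'}(M<2^jn_0)\le\delta$ for every $j$. Hence $W$ percolates at
$\beta'$, a contradiction.
\end{proof}

\section{The borderline kernel in the plane}\label{sec:plane}

We keep the notation of Section~\ref{sec:rel}, with $W=\Z^2$ and $R=\{0\}$. Let $\ell$ be one of the
integers in hypothesis~(b), and put $\cA=\{x:\ell<\norm x\le2\ell\}$. Define a translation-invariant
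kernel $b$ on $W$ by
\[
b(0,x)=\begin{cases}
c_0\ell^{-4}/4&\text{if }x\in\cA,\\
\ell^{-2}&\text{if }\{0,x\}\text{ is a translate of an edge of }\cT,\\
0&\text{otherwise.}
\end{cases}
\]
For large $\ell$ the first two cases are disjoint, $b\le J/4$, and
$|b|:=\sum_xb(0,x)\le C\ell^{-2}$. We only consider such $\ell$. Constants do not depend on $\ell$.
Write $\Pp^{J'}$ for the law with kernel $J'$.

\begin{lemma}[removing one scale]\label{lem:remove}
For every $K$, we have $\Pp^{J-b}(M<K\ell^2)<\delta/2$ for all sufficiently large such $\ell$.
\end{lemma}
\begin{proof}
Obtain $\Pp^J$ from $\Pp^{J-b}$ by adding independent edges of weight $b$. If $M<N$ before the
addition, then the clusters meeting $S$ contain at most $|S|N$ points of $W$. They are unchanged with
conditional probability at least $e^{-|S|N|b|}$. Treating the events $\{M<k\}$ and
$\{k\le M<K\ell^2\}$ separately, we get
\[
\Pp^{J-b}(M<K\ell^2)\le e^{Ck/\ell^2}\,\Pp^J(M<\infty)+e^{CK}\,\Pp^J(k\le M<\infty).
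\]
Choose $k$ so that the last term is less than $\delta/8$. Then take $\ell$ large and
use~\eqref{eq:seed}.
\end{proof}

\begin{lemma}[restoring it]\label{lem:restore}
There is an integer $K$, independent of $\ell$ and of $\beta'\in[\frac12,1]$, such that $W$ percolates
at $\beta'$ whenever $\Pp^{\beta'J-b}(M<K\ell^2)\le\delta/2$.
\end{lemma}
\begin{proof}
Suppose that $W$ does not percolate at $\beta'$. Start from the kernel $\beta'J-b$, and open each pair
$f$ at the rings of an independent Poisson clock of rate $b(f)$. Let $\Pp^t$ be the law at time
$t\in[0,1]$, and let $u^t_N$ and $U^t_N$ be the corresponding probabilities. All kernels that occur
lie between $J/4$ and $J$.

\emph{Step 1: counting mergers.} A cluster $C$ at time $1$ has finite mass. The sum of
$\min\{\nu(C')/N,1\}$ over the time-$t$ clusters $C'\subset C$ is at most $\nu(C)/N$ and is
nonincreasing in $t$. It drops by one at each merger of two clusters of mass at least $N$. So at most
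$\nu(C)/N$ such mergers occur in $C$. By mass transport, the expected number that occur at pairs
containing $0$ is at most $2/N$:
\[
\int_0^1\sum_xb(0,x)\,u^t_N(0,x)\,dt\le\frac2N .
\]
For $j\ge0$ put $a_j=K2^j$ and $N_j=a_j\ell^2$. Cut $[0,1)$ into consecutive intervals with lengths
proportional to $2^{-j/12}$. In the $j$th interval choose $t_j$ with
$\sum_xb(0,x)u^{t_j}_{N_j}(0,x)\le C2^{j/12}/N_j$. By Lemma~\ref{lem:surgery} and the definition
of $b$,
\begin{equation}\label{eq:avg}
\ell^{-2}\sum_{x\in\cA}U^{t_j}_{N_j}(0,x)\le C\ell^2\sum_xb(0,x)\,u^{t_j}_{N_j}(0,x)
\le Ca_j^{-11/12}.
\end{equation}

\emph{Step 2: a spread-out point reached in few steps.} Let
$Q=\{x:\ell<x_1\le2\ell,\ |x_2|\le\ell/2\}$, and let $Q'$ be its reflection in the diagonal. Both sets
lie in $\cA$ and have at least $\ell^2$ points. For an integer $k\ge1$ put
\[
X=iY+i'Y'+Y'' ,
\]
where $i,i'$ are uniform on $\{1,\dots,k\}$, the points $Y,Y''$ are uniform on $Q$, the point $Y'$ is
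uniform on $Q'$, and all five are independent. For all integers $r,r'$ we have
$\norm{rY+r'Y'}\ge\frac\ell2\max\{|r|,|r'|\}$, while $Q$ has diameter at most $\ell$. Hence, given
$Y,Y'$ and a point $x$, at most nine values of $(i,i')$ allow $X=x$. So the atoms of $X$ are at most
$9/(k\ell)^2$.

Let $X'$ be an independent copy of $X$. The two points are joined through $0$ by a chain of at most
$6k$ steps. Given the integer coefficients, each step is uniform on one of $\pm Q,\pm Q'$. Suppose
that $\Pp^{t_j}(M<N_j)\le\delta$. Then Lemma~\ref{lem:chain} with $\alpha=10/11$, Jensen's inequality
and~\eqref{eq:avg} give
\[
\E\,U^{t_j}_{N_j}(X,X')\le\E\,U^{t_j}_{N_j}(X,X')^\alpha\le Ck\,a_j^{-5/6}.
\]
Take $k=\lceil a_j^{2/3}\rceil$. By Lemma~\ref{lem:loss},
\begin{equation}\label{eq:hazard2}
\Pp^{t_j}(N_j\le M<N_{j+1})\le C\bigl(a_j^{-1/3}+a_j^{-1/6}\bigr)^{1/2}\le C'a_j^{-1/12}.
\end{equation}

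\emph{Step 3: induction.} Choose $K$ so that $\sum_jC'a_j^{-1/12}\le\delta/2$. Since $M$ is
nondecreasing in time, the hypothesis and~\eqref{eq:hazard2} give $\Pp^{t_j}(M<N_j)\le\delta$ for every
$j$, by induction. Hence $\Pp_{\beta'}(M<\infty)\le\delta<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}(b)]
Take $K$ from Lemma~\ref{lem:restore}, and then $\ell$ from Lemma~\ref{lem:remove}. The event
$\{M\ge K\ell^2\}$ is an increasing union of events depending on finitely many edges. So
$\Pp^{\beta'J-b}(M<K\ell^2)<\delta/2$ for some $\beta'\in[\frac12,1)$, and Lemma~\ref{lem:restore}
applies.
\end{proof}

\section{The corollaries, and the limits of the method}\label{sec:cor}

We use two standard facts~\cite{Gromov,VSC}. First, a finitely generated group that is not virtually
$\Z^k$ with $k\le2$ has at least cubic growth, and so its Cayley graphs satisfy (Sob) with $D=3$.
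Second, (Sob) is preserved by quasi-isometries between graphs of bounded degree.

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Comparison with a branching process gives $\beta_c\ge1/\Delta>0$. If there is an infinite cluster at
$\beta_c$, then (Sob) fails, by Theorem~\ref{thm:rel}(a) with $V=W=\Gamma$. This gives the statement
on return probabilities.

Suppose that some finitely generated subgroup is not virtually $\Z^k$ with $k\le2$. It is contained in
a subgroup $H$ generated by finitely many elements of the support of $J$, and $H$ has at least cubic
growth. So (Sob) holds with $D=3$ on every left coset of $H$, with the same constant. Summing over
cosets and using the subadditivity of $t\mapsto t^{1/3}$ gives (Sob) on $\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
Let $J$ be the adjacency kernel, so that $p=1-e^{-\beta}$. Let $B$ be a finite connected set of
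vertices containing the identity and a generating set of $H$. The set $W=HB$ induces a connected graph
on which $H$ acts freely with finitely many orbits. This graph is quasi-isometric to $H$, so it
satisfies (Sob).

If $H$ percolates at $\beta<\infty$, then so does $W$. By Theorem~\ref{thm:rel}(a), $W$ percolates at
some $\beta'<\beta$. Now raise the parameter to any $\beta''\in(\beta',\beta)$. A $\beta'$-cluster with
infinitely many points in $W$ meets infinitely many disjoint sets $\sigma B$ with $\sigma\in H$. Almost
surely, the added edges open all internal edges of infinitely many of these sets. So $H$ percolates at
$\beta''$.

It remains to exclude $p_c(H)=1$. The graph induced by $W$ has critical probability less than one,
since it is quasi-transitive of superlinear growth~\cite{DGRSY}. The same sprinkling then gives
$p_c(H)<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
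For $d\ge3$ use Corollary~\ref{cor:groups}, and for $s<2d$ use~\cite{Berger}. For $d=2$, the case
$s=4$ is Theorem~\ref{thm:rel}(b) with $V=W$, and the case $s>4$ is~\cite[Theorem~1.1]{Pei}. For $d=1$
and $s>2$ one has $\beta_c=\infty$. For $d=1$ and $s=2$ the transition is discontinuous by~\cite{AN}.
\end{proof}

\begin{remark}[use of the hypotheses]
The chain lemma loses an arbitrarily small power, which replaces the $\ell^2$ energy by an $\ell^p$
energy with $p>2$. The strict inequality $D>2$ absorbs this loss. In Theorem~\ref{thm:main}, (Deg)
bounds the overlap of seeds and the number of short open paths. It also makes a small change of
$\beta$ comparable to a weak ghost. No information on the lengths of edges is used, except in
Section~\ref{sec:plane}.
\end{remark}

\begin{remark}[what is not proved]
These results fall short of a classification. Both orders of transition occur at spectral dimension
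exactly two, and we have no criterion that separates them. We do not know whether transience of the
walk suffices for continuity, nor whether Corollary~\ref{cor:sub} holds for subgroups of quadratic
growth. The constants depend on the seeds, so we obtain no power law at criticality. Finally, both
quoted inequalities rely on independence in the way we use them. The proofs say nothing about strongly
correlated models such as level sets of the Gaussian free field.
\end{remark}

\end{document}
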